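\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\VV{\mathcal{V}}
\def\Hb{\overline{H}}
\def\sm{\smallsetminus}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Hodge--Riemann forms and the role of characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the conjecture of Larson, Novik and Stapledon on the determinants of the Hodge--Riemann forms of oriented pseudomanifolds. It is true in characteristic $2$. In any other characteristic it is true in degrees $0$ and $1$ and false in every higher degree. We also show that the algebraic $g$-conjecture depends on the characteristic. For each odd prime $p$ there is a triangulated $6$-sphere with no weak Lefschetz artinian reduction in characteristic $p$, and there is a rational homology $6$-sphere with no such reduction in characteristic $0$.
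\end{abstract}

\maketitle

\section{Introduction}

This paper determines the fields and degrees in which a conjecture of Larson, Novik and Stapledon \cite[Conjecture 8.1]{LNS} holds. That conjecture strengthens both the algebraic $g$-conjecture and the odd multiplicity conjecture of Papadakis and Petrotou \cite{PP23}. We begin with the notation of \cite{LNS} and then state the results.

Let $k$ be a field, let $d\ge2$, and let $\Delta$ be a pure $(d-1)$-dimensional simplicial complex on $V=\{1,\dots,n\}$. Faces of size $d-1$ are called \emph{ridges}. We assume that $\Delta$ is a \emph{connected pseudomanifold}: each ridge lies in exactly two facets, and the resulting graph on the facets, the \emph{dual graph}, is connected. We also fix an orientation over $k$, that is, a cycle $\sum_G\epsilon_GG$ over $k$ in which every facet has coefficient $\epsilon_G=\pm1$.

Put $K=k(a_{i,j}:1\le i\le d,\ j\in V)$ and $\theta_i=\sum_ja_{i,j}x_j$. For $F\subset V$ of size $d$, let $[F]$ be the maximal minor of $(a_{i,j})$ on the columns in $F$. The quotient $H(\Delta)=K[\Delta]/(\theta_1,\dots,\theta_d)$ of the Stanley--Reisner ring has an isomorphism $\deg\colon H^d(\Delta)\to K$, which sends the monomial $x_G=\prod_{j\in G}x_j$ of a facet to $\epsilon_G/[G]$. Let $\Hb(\Delta)$ be the quotient of $H(\Delta)$ by the kernel of the pairing $(y,z)\mapsto\deg(yz)$, and put $\ell=x_1+\dots+x_n$. For $0\le q\le d/2$, the \emph{Hodge--Riemann form} on $\Hb^q(\Delta)$ is $(y,z)\mapsto\deg(\ell^{d-2q}yz)$. When it is nondegenerate, it has a determinant $D_q\in K^\times/(K^\times)^2$.

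Say that $\Delta$ has the \emph{odd multiplicity property in degree $q$} if this form is nondegenerate and, for every $F\subset V$ of size $d$,
\[
\ord_{[F]}(D_q)\text{ is odd}\iff F\text{ is a facet of }\Delta.
\]
Here $\ord_{[F]}$ is the order of vanishing along the irreducible polynomial $[F]$.

Larson, Novik and Stapledon conjectured that this property always holds. They proved it for $k$-homology manifolds in three cases: when $q=d/2$, when $\Char k=2$, and when $\Char k=0$ and the integral homology of $\Delta$ and of all its links has no $2$-torsion \cite[Theorems 1.1 and 1.3]{LNS}. For pseudomanifolds they proved it when $q=0$, and when $q=1$ and $\Char k\in\{0,2\}$ \cite[Theorem 4.1 and Remark 8.4]{LNS}.

\begin{theorem}\label{thm:main}
Fix a field $k$ and integers $d\ge2$ and $0\le q\le d/2$. The odd multiplicity property holds in degree $q$ for all connected oriented pseudomanifolds of dimension $d-1$ if and only if $\Char k=2$ or $q\le1$.
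\end{theorem}

In characteristic $2$ we also extend the formula of \cite[Theorem 1.1]{LNS} from homology manifolds to pseudomanifolds. By Theorem~\ref{thm:main}, no such extension exists in another characteristic when $d\ge4$.

\begin{theorem}\label{thm:middle}
Suppose that $\Char k=2$ and that $d$ is even. For every connected pseudomanifold $\Delta$ of dimension $d-1$,
\[
D_{d/2}=\prod_{G\text{ facet of }\Delta}[G]\in K^\times/(K^\times)^2 .
\]
\end{theorem}

The counterexamples behind Theorem~\ref{thm:main} are singular, and their Hodge--Riemann forms are nondegenerate. One might still hope that the conjecture holds for spheres, or at least that nondegeneracy does. Both hopes are false.

Let $L$ be a field. An \emph{artinian reduction} of $L[\Delta]$ is a quotient $A$ by a linear system of parameters. When $\Delta$ is a homology sphere over $L$, we say that $A$ has the \emph{strong Lefschetz property in degree $q$} if $y^{d-2q}\colon A^q\to A^{d-q}$ is bijective for some $y\in A^1$. Here a \emph{homology sphere} is a complex in which the link of every face $G$, including $G=\varnothing$, has the homology of $S^{d-1-|G|}$. If $d=2q+1$, then $\dim A^q=\dim A^{q+1}$, so a failure in degree $q$ is also a failure of the weak Lefschetz property.

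\begin{theorem}\label{thm:oddp}
Let $p$ be an odd prime, let $d=7$ or $d\ge9$, and put $q=\lfloor (d-1)/2\rfloor$. There is a triangulation $\Delta$ of $S^{d-1}$ such that, for every field $L$ of characteristic $p$, no artinian reduction of $L[\Delta]$ has the strong Lefschetz property in degree $q$.
\end{theorem}

\begin{theorem}\label{thm:zero}
For each $m\ge3$ there is a $2m$-dimensional complex $\Delta$ such that, for every field $L$ with $\Char L\neq2$, the complex $\Delta$ is a homology sphere over $L$ and no artinian reduction of $L[\Delta]$ has the weak Lefschetz property.
\end{theorem}

Taking $L=K$ shows that neither the restriction on the characteristic nor the hypothesis on $2$-torsion can be deleted from \cite[Theorem 1.3]{LNS}. The strong Lefschetz property for all simplicial cycles over all infinite fields was announced in \cite{APP}; see also \cite{Adi}. Theorems~\ref{thm:oddp} and~\ref{thm:zero} contradict that statement in every characteristic other than $2$. They do not affect the characteristic $2$ theorems of \cite{PP20,APP,KX}, the numerical $g$-theorem for simplicial spheres that follows from them, or the weak Lefschetz theorem in degrees at most $(d-1)/p$ of \cite{KLS}.

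Both constructions exploit the fact that the van Kampen obstruction is $2$-torsion. Avramidi, Okun and Schreve \cite{AOS} used this fact to place complexes with odd torsion inside triangulated spheres, and so disproved the $\F_p$-Singer conjecture. The proof of Theorem~\ref{thm:oddp} applies their idea to a different complex.

Section~\ref{sec:deg} collects known facts about the degree map. Section~\ref{sec:examples} gives the counterexamples for Theorem~\ref{thm:main}. Sections~\ref{sec:one} and~\ref{sec:two} treat degree one and characteristic $2$. Section~\ref{sec:spheres} contains the topological constructions and is independent of the preceding sections. The theorems are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:further} lists what remains open.

\section{Degree maps}\label{sec:deg}

We view $\deg$ as a functional on the degree $d$ part of $K[x]=K[x_1,\dots,x_n]$. Then $\Hb^q(\Delta)$ is the quotient of $K[x]_q$ by the polynomials that pair to zero with $K[x]_{d-q}$. If $[F]\ne0$, the $x_j$ with $j\notin F$ form a basis of $H^1(\Delta)$, and the same holds for any other linear system of parameters.

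Let $R$ be the localization of $k[a_{i,j}]$ at the brackets of the facets. For a non-face $F$ of size $d$, let $\ev_F\colon R\to K$ set $a_{1,j}=0$ for all $j\in F$. Thus $\ev_F([F])=0$. The forms $\theta_1^F=\sum_{j\notin F}a_{1,j}x_j,\theta_2,\dots,\theta_d$ are a linear system of parameters, with its own degree map $\deg_F$.

\begin{proposition}[{\cite[Theorem 3.2]{KX}, \cite[Lemma 2.4, Proposition 2.6, Corollary 2.7]{LNS}}]\label{prop:formula}
If $f\in k[x]_d$, then $\deg(f)\in R$ and $\deg_F(f)=\ev_F(\deg f)$. Given scalars $\xi=(\xi_1,\dots,\xi_d)$ in an extension of $K$ and a facet $G$, let $\xi_G$ be the vector supported on $G$ with $\theta_i(\xi_G)=\xi_i$ for all $i$. Then, for $f\in K[x]_d$,
\begin{equation}\label{eq:formula}
\deg(f)=\sum_{G\text{ facet}}\frac{\epsilon_G\,f(\xi_G)}{[G]\,x_G(\xi_G)}
\end{equation}
whenever the denominators are nonzero. The same formula computes $\deg_F$ if $\theta_1$ and $[G]$ are replaced by $\theta_1^F$ and $\ev_F([G])$.
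\end{proposition}

For a set $T$ of $d+1$ vertices, Cramer's rule gives a vector $r_T$ supported on $T$, with coordinates $\pm[T\sm j]$, on which all the $\theta_i$ vanish. By \cite[Lemma 3.1 and Example 3.2]{LNS}, no bracket divides $\ell(r_T)$, and the degree map of the boundary of $T$ is
\begin{equation}\label{eq:simplex}
\deg_{\partial T}(f)=\pm\frac{f(r_T)}{\prod_{j\in T}[T\sm j]}.
\end{equation}

\begin{proposition}[{\cite[Theorem 4.1]{LNS}}]\label{prop:q0}
The order $\ord_{[F]}(\deg\ell^d)$ is $-1$ if $F$ is a facet and $0$ otherwise.
\end{proposition}

For $I=(j_1,\dots,j_d)\in V^d$, put $a_I=a_{1,j_1}\cdots a_{d,j_d}$ and $x_I=x_{j_1}\cdots x_{j_d}$. The square root of a monomial that is not a square is defined to be $0$.

\begin{proposition}[{\cite[Theorem 4.4]{KX}, \cite[Theorems 1.1 and 1.4]{KLS}}]\label{prop:char2}
Suppose that $\Char k=2$. Then $\deg(\ell^{d-2q}u^2)\ne0$ for all nonzero $u\in\Hb^q(\Delta)$ with $q\le d/2$. Moreover, for every monomial $f$ of degree $d$,
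\[
\deg(f)=\sum_{I\in V^d}a_I\deg\big(\sqrt{x_If}\big)^2 .
\]
\end{proposition}

\section{A family of pseudomanifolds}\label{sec:examples}

The examples consist of two subdivisions of the boundary of a simplex that share a skeleton and are joined by a tube.

Let $d\ge4$ and $W=\{1,\dots,d+1\}$, and take further vertices $z_i,z_i'$ for $i\in W$. For $J\subset W$ with $|J|\le2$, put $T_J=(W\sm J)\cup\{z_i:i\in J\}$. Ordered by $|J|$, these sets begin a shelling of the boundary of a cross-polytope, so they form a $d$-ball. Let $S$ be its boundary sphere. The facets of $S$ are the sets $T_J\sm l$ with $|J|=2$ and $l\in W\sm J$. Define $T'_J$ and $S'$ in the same way using the $z_i'$. Orient both balls so that $W=T_\varnothing=T'_\varnothing$ has coefficient $1$. A common face of $S$ and $S'$ has at most $d-2$ vertices, so they have no common ridge.

Put $\tau=W\sm\{1,2,3\}$. Then $G=\tau\cup\{z_1,z_2\}$ and $G'=\tau\cup\{z_1',z_2'\}$ are facets of $S$ and $S'$. The simplices
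\[
U_1=\tau\cup\{z_1,z_2,z_2'\},\qquad U_2=\tau\cup\{z_2,z_1',z_2'\}
\]
form a ball $U$, the join of $\tau$ with a square whose boundary is $z_2\to z_1\to z_2'\to z_1'\to z_2$. We can therefore orient $U$ so that both $G$ and $G'$ cancel in the cycle $S+S'+\partial U$. Let $\Delta_d$ be the support of this cycle. The sphere $\partial U$ meets $S$ in the simplex $G$ and meets $S'$ in the simplex $G'$. So $\Delta_d$ has the same facets, ridges and dual graph as the connected sum of the three spheres, and it is a connected oriented pseudomanifold.

\begin{proposition}\label{prop:examples}
Suppose that $\Char k\ne2$ and $2\le q\le d/2$. The Hodge--Riemann form on $\Hb^q(\Delta_d)$ is nondegenerate, and $\ord_{[F]}(D_q)$ is odd for the non-face $F=W\sm1$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of all the $T_J$, $T'_J$ and $U_i$. Formula \eqref{eq:formula} is linear in the cycle, so
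\[
\deg=\sum_{T\in\mathcal T}c_T\deg_{\partial T},
\]
where $c_W=2$ and $c_T=\pm1$ for $T\neq W$.

Order $\mathcal T$ by $|J|$, with $U_1$ and $U_2$ last. Every member after $W$ has a subset of size at most $2$ that lies in no earlier member. These subsets are $\{z_i:i\in J\}$, $\{z'_i:i\in J\}$, $\{z_1,z_2'\}$ and $\{z_2,z_1'\}$. A monomial is nonzero at $r_T$ exactly when its support lies in $T$. By triangularity, the map $K[x]_e\to K^{\mathcal T}$, $f\mapsto(f(r_T))_T$, is onto for every $e\ge2$.

Apply this for $e=q$ and $e=d-q$, and use \eqref{eq:simplex}. Since every $c_T$ is nonzero in $k$, evaluation identifies $\Hb^q(\Delta_d)$ with $K^{\mathcal T}$. The Hodge--Riemann form becomes diagonal, with entries
\[
\pm\frac{c_T\,\ell(r_T)^{d-2q}}{\prod_{j\in T}[T\sm j]}.
\]
Exactly three members of $\mathcal T$ contain $F$, namely $W$, $T_{\{1\}}$ and $T'_{\{1\}}$. The product of the entries therefore has order $-3$ along $[F]$.
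\end{proof}

\section{The degree one case}\label{sec:one}

Here $k$ is arbitrary. The goal of this section is the following result.

\begin{proposition}\label{prop:one}
Let $d\ge3$, and let $F$ be a non-face of size $d$. The form $B(y,z)=\deg_F(\ell^{d-2}yz)$ on $K[x]_1$ has rank $n-d$.
\end{proposition}

We start with some linear algebra. Let $E$ be a finite-dimensional vector space over a field $L$, and let $h$ be a linear form on $E$ with algebraically independent coefficients. For $r,b\in E$ with $r\ne0$, define a bilinear form on $E^*$ by
\[
\beta_{r,b}(y,z)=\frac{y(b)z(r)+y(r)z(b)}{h(r)}-\frac{y(r)z(r)h(b)}{h(r)^2}.
\]
This is the derivative of $yz/h$ at $r$ in the direction $b$. It is linear in $b$ and is unchanged when $r$ is rescaled. Note that
\[
\beta_{b,b}(y,z)=y(b)z(b)/h(b)\qquad\text{and}\qquad\beta_{r,b}(y,h)=y(b).
\]
Ranks are taken over the field generated over $L$ by the coefficients of $h$. Specializing $h$ can only lower a rank.

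The first lemma is a characteristic-free form of the non-splitting flag criterion of Curran and Cattani \cite{CC}.

\begin{lemma}\label{lem:flag}
Let $b_1,\dots,b_s$ be nonzero vectors that span $E$, and suppose that no proper nonempty subfamily sums to zero. Then $\sum_i\beta_{b_i,b_i}$ has rank at least $\dim E-1$. It is nondegenerate if $\sum_ib_i\ne0$.
\end{lemma}

\begin{proof}
We use induction on $\dim E$, the case $E=0$ being trivial. Choose a basis of $E$ among the $b_i$, and let $\varphi$ be one of its coordinate functions, chosen so that $\varphi(\sum b_i)\neq0$ if $\sum b_i\ne0$. Put $E'=\ker\varphi$, and identify $(E')^*$ with the span of the other coordinate functions. The $b_i$ in $E'$ span $E'$ and form a proper subfamily. By induction, their form $B'$, defined with a generic $h'\in(E')^*$, is nondegenerate.

Set $h=\varphi+\varepsilon h'$ for an indeterminate $\varepsilon$. With respect to $E^*=L\varphi\oplus(E')^*$, the Gram matrix is
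\[
\begin{pmatrix}\varphi(\sum b_i)+O(\varepsilon)&O(1)\\O(1)&\varepsilon^{-1}B'+O(1)\end{pmatrix}.
\]
The lower right block is nonsingular, and so is the whole matrix if $\varphi(\sum b_i)\ne0$.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $C=\beta_{r,b}+\sum_i\beta_{r_i,b_i}$, where neither $b$ nor any $r_i$ lies in $Lr$. Using bars for images in $E/Lr$, put $\overline C=\beta_{\bar b,\bar b}+\sum_i\beta_{\bar r_i,\bar b_i}$. Then $\rank C\ge1+\rank\overline C$.
\end{lemma}

\begin{proof}
Choose $\eta\in E^*$ with $\eta(r)=1$, and set $h=h_0+\varepsilon\eta$, where $h_0$ is generic in $r^\perp=(E/Lr)^*$. Use the basis consisting of $\varepsilon\eta$ and a basis of $r^\perp$. The Gram matrix is then regular at $\varepsilon=0$. There, for $y,z\in r^\perp$, its entries are
\[
C(\varepsilon\eta,\varepsilon\eta)=-h_0(b),\qquad C(\varepsilon\eta,y)=y(b),\qquad C(y,z)=\sum_i\beta_{\bar r_i,\bar b_i}(y,z).
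\]
The first entry is nonzero, and its Schur complement is $\overline C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
The parameters lie in the kernel of $B$, so it suffices to prove that $\rank B\ge n-d$.

Write $g=\theta_1^F$ and $h=\theta_2$, and let $L=k(a_{i,j}:i\ne2)$. Let $E\subset L^n$ be the common kernel of $g,\theta_3,\dots,\theta_d$, and let $E_F\subset E$ consist of the vectors supported on $F$. Then $\dim E=n-d+1$ and $\dim E_F=2$, and $h$ restricts to a generic linear form on $E$. For a ridge $\tau$, let $\langle\tau\rangle$ be the minor of $g,\theta_3,\dots,\theta_d$ on the columns $\tau$. It is nonzero exactly when $\tau\not\subset F$. For a facet $G$, the vectors of $E$ supported on $G$ are the multiples of a vector $r_G$ with coordinates $\pm\langle G\sm i\rangle$.

Call a facet \emph{ordinary} if it has at least two vertices outside $F$. Let $\rho_1,\dots,\rho_s$ be the ridges contained in $F$, where possibly $s=0$. Partition the facets into \emph{blocks}: each ordinary facet is a block, and the two facets containing each $\rho_i$ form a block. There are at least two blocks.

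\smallskip
\emph{Step 1: the contribution of a block.}
Apply \eqref{eq:formula} to $\deg_F(f)$, with $f=\ell^{d-2}yz$ and $\xi=(\delta,1,0,\dots,0)$ for an indeterminate $\delta$. We compute the contribution of each block at $\delta=0$.

An ordinary facet $G$ contributes $\pm f(r_G)/(h(r_G)x_G(r_G))$. This equals $\beta_{b_G,b_G}(y,z)$, where
\[
b_G=\pm\frac{\ell(r_G)^{d-2}}{x_G(r_G)}\,r_G\ne0.
\]

Now let $\rho\subset F$ be a ridge, lying in the facets $\rho\cup w$ and $\rho\cup w'$. Let $r=r_\rho\in E_F$ be the vector of signed maximal minors of $\theta_3,\dots,\theta_d$ on $\rho$. Its support is $\rho$, and $\ell(r)\ne0$. Choose $\nu_w\in L^n$ supported on $\rho\cup w$ and killed by $\theta_3,\dots,\theta_d$, with $g(\nu_w)=1$. Its $w$th coordinate is $1/a_{1,w}$. Choose $\nu_{w'}$ likewise, and put $\nu=\nu_w-\nu_{w'}\in E$.

For $G=\rho\cup w$, the vector $\xi_G$ is proportional to $\zeta=r+t\nu_w$, where $t=\delta h(\zeta)=\delta h(r)+O(\delta^2)$. Also $\epsilon_G\ev_F([G])=\pm a_{1,w}h(r)$, with opposite signs for $w$ and $w'$. The term of $G$ is thus $\pm\Psi(\zeta)/(\delta h(r))$, where $\Psi=f/(hx_\rho)$. At $\delta=0$, the sum of the two terms is $\pm(\partial_\nu\Psi)(r)$. Write $\pm\Psi=\omega\cdot yz/h$ with $\omega=\pm\ell^{d-2}/x_\rho$. By the product rule and Euler's identity for $yz/h$, the block contributes $\beta_{r_\rho,b_\rho}(y,z)$, where
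\[
b_\rho=\omega(r)\,\nu+(\partial_\nu\omega)(r)\,r\qquad\text{and}\qquad\omega(r)\ne0 .
\]

We have attached a vector $b_\gamma\in E$ to each block $\gamma$, and
\[
B=\sum_{G\text{ ordinary}}\beta_{b_G,b_G}+\sum_{i=1}^s\beta_{r_{\rho_i},b_{\rho_i}}.
\]
Since $B(y,h)=0$ for all $y$, we have $\sum_\gamma b_\gamma=0$.

\smallskip
\emph{Step 2: if $X$ is a proper nonempty set of blocks, then $\sum_{\gamma\in X}b_\gamma\notin E_F$.}
As the dual graph is connected, some ridge $\tau$ lies in exactly one facet $G_0$ of the blocks in $X$. By the definition of the blocks, there is a vertex $j\in\tau\sm F$. The $j$th coordinate of $b_\gamma$ is the contribution of $\gamma$ to $B(x_j,h)$. By \eqref{eq:formula}, the $j$th coordinate of $\sum_{\gamma\in X}b_\gamma$ is therefore
\begin{equation}\label{eq:coordinate}
\sum_{G}\pm\frac{\ell(r_G)^{d-2}}{\prod_{i\in G\sm j}\langle G\sm i\rangle},
\end{equation}
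where $G$ runs over the facets in the blocks of $X$ that contain $j$.

If $|\tau\sm F|\ge2$, put $P=\langle\tau\rangle$, which is irreducible by \cite[Lemma 4.2]{LNS}. Otherwise put $P=\langle\tau\rangle/a_{1,j}$, a generic determinant of size $d-2$. In both cases $P$ involves every column in $\tau\sm j$, so it divides no $\langle\tau'\rangle$ with $j\in\tau'\ne\tau$. Moreover, $P$ is homogeneous in each column, and the summands $\pm\langle G_0\sm i\rangle$ of $\ell(r_{G_0})$ have distinct multidegrees. If $P$ divided $\ell(r_{G_0})$, it would divide each summand, which is false for $i\in\tau\sm j$. So exactly one term of \eqref{eq:coordinate} has a pole along $P$, and the sum is nonzero.

\smallskip
\emph{Step 3: $E$ is spanned by the $b_G$ for ordinary $G$, the $r_{\rho_i}$, and, if $s>0$, the vector $b_{\rho_1}$.}
Let $y\in L[x]_1$ vanish on these vectors. Then $y(r_G)=0$ for every facet $G$. So the coefficients of $y$ on $G$ agree with those of a unique $y_G$ in the span of $g,\theta_3,\dots,\theta_d$. If $G$ and $G'$ share a ridge $\tau\not\subset F$, then $y_G=y_{G'}$ because $\langle\tau\rangle\ne0$. If they share $\rho_1$, then $y_G-y_{G'}=cg$ for a scalar $c$, and $c=y(\nu)=0$.

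The dual graph stays connected when the edges $\rho_2,\dots,\rho_s$ are deleted. Otherwise, the mod $2$ boundary of a component would be a nonzero $(d-2)$-cycle in a proper subcomplex of $\partial F$. Hence all the $y_G$ are equal to $y$, and $y$ vanishes on $E$.

\smallskip
\emph{Step 4: the rank.}
Let $E_0\subset E_F$ be the span of the $r_{\rho_i}$. These vectors have distinct supports, so $\dim E_0=\min(s,2)$. If $s\ge1$, apply Lemma~\ref{lem:contract} to the term of $\rho_1$. If $s\ge2$, the images of $r_{\rho_2},\dots,r_{\rho_s}$ are then nonzero and proportional. Their terms combine into a single term with direction $b_{\rho_2}+\dots+b_{\rho_s}$, and we apply Lemma~\ref{lem:contract} to that term. Step 2 supplies the remaining hypotheses in both applications.

We arrive at a form $\sum\beta_{\bar b,\bar b}$ on $(E/E_0)^*$. Here $b$ runs over the $b_G$ and, when they are present, $b_{\rho_1}$ and $b_{\rho_2}+\dots+b_{\rho_s}$. This family has at least two members, and it satisfies the hypotheses of Lemma~\ref{lem:flag} by Steps 2 and 3. Therefore
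\[
\rank B\ge\dim E_0+\dim(E/E_0)-1=n-d.\qedhere
\]
\end{proof}

\section{Valuations in characteristic 2}\label{sec:two}

In this section $\Char k=2$. For pseudomanifolds, the dimension of $\Hb^q(\Delta)$ can drop when the parameters are specialized \cite[Example 8.2]{LNS}. We avoid this difficulty by specializing one linear functional at a time. The following proposition is a valuation-theoretic version of the almost anisotropy in \cite[Proposition 5.6 and Remark 8.6]{LNS}.

\begin{proposition}\label{prop:even}
Let $q\le d/2$, and let $u\in\Hb^q(\Delta)$ be nonzero with $\deg(\ell^{d-q}u)=0$. Then $\ord_{[F]}\deg(\ell^{d-2q}u^2)$ is even for every $F\subset V$ of size $d$.
\end{proposition}

\begin{proof}
Put $e=\lceil d/2\rceil$, and define $\lambda\colon K[x]_e\to K$ by $\lambda(f)=\deg(\ell^{\lfloor d/2\rfloor-q}uf)$. This functional kills $\ell^e$ and all multiples of the $\theta_i$. Put $s_I=\sqrt{x_I}$ if $d$ is even, and $s_I=\sum_j\sqrt{x_Ix_j}$ if $d$ is odd. Since squaring is additive, Proposition~\ref{prop:char2} gives
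\begin{equation}\label{eq:parseval}
0\ne\deg(\ell^{d-2q}u^2)=\sum_{I\in V^d}a_I\,\lambda(s_I)^2 .
\end{equation}

Let $\OO\subset K$ be the valuation ring of $[F]$ and $\kappa$ its residue field. Rescaling $u$ multiplies \eqref{eq:parseval} by a square. We may thus assume that $\lambda$ sends monomials to $\OO$ and has nonzero reduction $\bar\lambda\colon\kappa[x]_e\to\kappa$. We will show that \eqref{eq:parseval} is then a unit of $\OO$. Suppose instead that
\begin{equation}\label{eq:vanish}
\sum_I\bar a_I\,\bar\lambda(s_I)^2=0 .
\end{equation}

For fixed $\bar\lambda$, the left side is linear in the first row of $(\bar a_{i,j})$. It becomes zero if that row is replaced by row $i\ge2$. Indeed, the terms with $j_1\ne j_i$ then cancel in pairs. If $I'$ denotes the other $d-2$ entries of $I$, the terms with $j_1=j_i$ and fixed $I'$ add up to a multiple of
\[
\sum_j\bar a_{i,j}^2\,\bar\lambda(x_js_{I'})^2=\bar\lambda(\bar\theta_is_{I'})^2=0.
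\]

On the columns $F$, the matrix $(\bar a_{i,j})$ is singular and its last $d-1$ rows are independent. So there are $c_2,\dots,c_d\in\kappa$ such that $a'_{1,j}=\bar a_{1,j}-\sum_{i\ge2}c_i\bar a_{i,j}$ vanishes for $j\in F$. By the preceding paragraph, \eqref{eq:vanish} remains true with $a'_{1,j}$ in place of $\bar a_{1,j}$.

The $c_i$, the $a'_{1,j}$ with $j\notin F$, and the $\bar a_{i,j}$ with $i\ge2$ generate $\kappa$ over $k$. There are $dn-1$ of them, so they are algebraically independent. Distinct squarefree monomials in them are therefore linearly independent over $\kappa^2$. Hence $\bar\lambda(s_I)=0$ whenever $j_1\notin F$. Every monomial of degree $e$ that involves a vertex outside $F$ equals such an $s_I$.

It follows that $\bar\lambda$ factors through $\kappa[x]/(\bar\theta_2,\dots,\bar\theta_d,\,x_j:j\notin F)$. This is a polynomial ring in one variable. The image of $\ell$ in it is nonzero, because the coefficients of $\bar\theta_2,\dots,\bar\theta_d$ are algebraically independent. As $\bar\lambda(\ell^e)=0$, we get $\bar\lambda=0$, a contradiction.
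\end{proof}

\section{Subcomplexes of spheres}\label{sec:spheres}

All complexes in this section are finite. The \emph{deleted product} $\widetilde\Gamma$ of a complex $\Gamma$ is the union of the cells $\sigma\times\tau$, where $\sigma$ and $\tau$ are disjoint faces. The group $\Z/2$ acts on it by exchanging the factors. We use three known results. The first two are the following.

\begin{enumerate}
\item[(A)] (Haefliger--Weber \cite{Web}.) Suppose that $\dim\Gamma=m$ and $2e\ge3(m+1)$. If there is a map $\widetilde\Gamma\to S^{e-1}$ that is equivariant for the antipodal action, then $\Gamma$ has a piecewise linear (PL) embedding in $\R^e$.
\item[(B)] (Adiprasito--Pat\'akov\'a \cite[Theorem 2]{AP}.) If $\Gamma$ has a PL embedding in $S^e$, then $\Gamma$ is a subcomplex of some triangulation of $S^e$.
\end{enumerate}

To state the third, let $\dim\Gamma=m$, and write $\sigma^*\in H^m(\Gamma;\Z)$ for the class dual to an oriented $m$-face $\sigma$. Reading off the cellular cochain complex in top degree, we see that $\VV(\Gamma)=H^{2m}(\widetilde\Gamma/(\Z/2);\Z)$ is the quotient of $H^m(\Gamma;\Z)\otimes H^m(\Gamma;\Z)$ by the relations
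\begin{equation}\label{eq:relations}
\alpha\otimes\beta=(-1)^m\beta\otimes\alpha,\qquad\sigma^*\otimes\tau^*=0\ \text{ if }\sigma\cap\tau\ne\varnothing .
\end{equation}
Let $g\colon\Gamma\to\R^{2m}$ be linear on faces and generic on vertices. The \emph{van Kampen obstruction} is
\[
o(\Gamma)=\sum_{\{\sigma,\tau\}}(g\sigma\cdot g\tau)\,\sigma^*\otimes\tau^*\in\VV(\Gamma).
\]
The sum is over unordered pairs of disjoint $m$-faces, and $g\sigma\cdot g\tau$ is the intersection number.

\begin{enumerate}
\item[(C)] (van Kampen, Shapiro, Wu; see \cite[Section 3]{Mel}.) The class $o(\Gamma)$ does not depend on $g$, and $2o(\Gamma)=0$. If $m\ge3$ and $o(\Gamma)=0$, then $\Gamma$ has a PL embedding in $\R^{2m}$.
\end{enumerate}

\begin{proposition}\label{prop:skeleton}
Let $e=6$ or $e\ge8$, and let $N$ be a closed triangulated $e$-manifold with the $\F_2$-homology of $S^e$. Then the $\lceil e/2\rceil$-skeleton $\Gamma$ of $N$ is a subcomplex of a triangulation of $S^e$.
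\end{proposition}

\begin{proof}
Remove from $N$ a point outside $\Gamma$, obtaining an $\F_2$-acyclic manifold $U$. Let $C$ be the complement of the diagonal in $U\times U$. By duality, $H_i(U\times U,C;\F_2)\cong H_{i-e}(U;\F_2)$. So $C$ has the $\F_2$-homology of $S^{e-1}$.

Let $\overline C=C/(\Z/2)$. This space is the complement of a subpolyhedron in the symmetric square of $N$, so it is homotopy equivalent to a finite complex $Y$. The Gysin sequence of the double cover gives injections $H^i(Y;\F_2)\to H^{i+1}(Y;\F_2)$ for all $i\ge e$. Hence
\[
H^i(Y;\F_2)=0\qquad\text{for }i\ge e.
\]

Consider the $S^{e-1}$-bundle over $Y$ associated with the double cover and the antipodal action. The first obstruction to a section lies in $H^e(Y;\Z')$, where $\Z'$ is a possibly twisted copy of $\Z$. It is pulled back from $\R\mathbb P^\infty$, so it is killed by $2$. The group $H^e(Y;\Z')$ is finitely generated, and its reduction mod $2$ injects into $H^e(Y;\F_2)=0$. So this group has odd order, and the first obstruction vanishes. Since $\pi_e(S^{e-1})=\Z/2$, the second obstruction lies in $H^{e+1}(Y;\F_2)=0$. The bundle therefore has a section over the $(e+1)$-skeleton of $Y$.

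Now $\widetilde\Gamma\subset C$ and $\dim\widetilde\Gamma\le e+1$. By cellular approximation, the bundle has a section over $\widetilde\Gamma/(\Z/2)$. Such a section is an equivariant map $\widetilde\Gamma\to S^{e-1}$. The hypothesis on $e$ gives $2e\ge3(\lceil e/2\rceil+1)$, so (A) and (B) finish the proof.
\end{proof}

When $2$ is invertible, there is no restriction at all on the middle-dimensional subcomplexes of a homology sphere.

\begin{proposition}\label{prop:universal}
Let $m\ge3$. Every $m$-dimensional complex $\Gamma$ is a subcomplex of a $2m$-dimensional complex that is a homology sphere over every field $L$ with $\Char L\ne2$.
\end{proposition}

\begin{proof}
After enlarging $\Gamma$, we may assume that it is pure. In this proof, \emph{acyclic} means nonempty and acyclic over every such $L$. We construct a simplicial map $\varphi\colon\Pi\to\Gamma$ with acyclic fibers, embed $\Pi$ in $S^{2m}$, and collapse the fibers.

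\smallskip
\emph{Step 1: the complex $\Pi$.}
Suppose that we stellarly subdivide an $m$-face containing a vertex $v$. Sending the new vertex to $v$ defines a simplicial map to the original complex, and its fibers are points and segments.

Take each pair $(\sigma,v)$ in turn, where $\sigma$ is an $m$-face of $\Gamma$ and $v\in\sigma$. Perform $m$ successive subdivisions of this kind inside $\sigma$, so as to create an $m$-face $s_{\sigma,v}$ spanned by $v$ and $m$ new vertices. We obtain a subdivision $\Gamma'$ and a simplicial map $\psi\colon\Gamma'\to\Gamma$ with $\psi(s_{\sigma,v})=v$. Its fibers are acyclic by the Vietoris--Begle theorem, and exactly one face maps onto each $\sigma$. For fixed $\sigma$, the simplices $s_{\sigma,v}$ are disjoint, and $s_{\sigma,v}$ meets $\partial\sigma$ only in $v$.

Replace each $s=s_{\sigma,v}$ by a complex $Z_{\sigma,v}$ that triangulates $\partial s$ with an $m$-cell attached by a map of degree $2$, and in which $\partial s$ is an induced subcomplex. For example, take the six-vertex $\R\mathbb P^2$ with the boundary of a missing triangle, and apply $m-2$ one-point suspensions at vertices of that boundary. Call the resulting complex $\Pi$. Define $\varphi$ to send $Z_{\sigma,v}$ to $v$ and to agree with $\psi$ elsewhere. Both $Z_{\sigma,v}$ and $s$ are acyclic, and there is a map $Z_{\sigma,v}\to s$ fixing $\partial s$. By the Mayer--Vietoris sequence, the fibers of $\varphi$ are acyclic.

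The interior of $\sigma$ stays connected when the $s_{\sigma,v}$ are removed. So all the remaining $m$-faces in $\sigma$ have class $\pm\varphi^*\sigma^*$ in $H^m(\Pi;\Z)$. Likewise, all $m$-faces of $Z_{\sigma,v}$ have the same class $\pm\zeta_{\sigma,v}$. The coboundary of an $(m-1)$-face of $\partial s_{\sigma,v}$ shows that
\begin{equation}\label{eq:half}
\varphi^*\sigma^*=\pm2\zeta_{\sigma,v}\qquad\text{for every }v\in\sigma .
\end{equation}
Both $\varphi^*\sigma^*$ and $\zeta_{\sigma,v}$ are represented by $m$-faces that contain $v$. So, for $m$-faces $t,t'$ of $\Pi$, the relations \eqref{eq:relations} give
\begin{equation}\label{eq:local}
t^*\otimes t'^*=0\ \text{ in }\VV(\Pi)\qquad\text{if }\varphi(t)\cap\varphi(t')\ne\varnothing .
\end{equation}

\smallskip
\emph{Step 2: $o(\Pi)=0$.}
By \eqref{eq:half}, each $\alpha\in H^m(\Gamma;\Z)$ has a class $\alpha'\in H^m(\Pi;\Z)$ with $2\alpha'=\varphi^*\alpha$. Put
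\[
\Theta(\alpha\otimes\beta)=\alpha'\otimes\varphi^*\beta=2\alpha'\otimes\beta'=\varphi^*\alpha\otimes\beta'\in\VV(\Pi).
\]
These expressions show that $\Theta$ is independent of the choices, is bilinear, and respects the first relation in \eqref{eq:relations}. If $v\in\sigma\cap\tau$, then $\Theta(\sigma^*\otimes\tau^*)=\pm\zeta_{\sigma,v}\otimes\varphi^*\tau^*=0$ by \eqref{eq:local}. So $\Theta$ is a homomorphism $\VV(\Gamma)\to\VV(\Pi)$.

Let $g\colon\Gamma\to\R^{2m}$ be generic, and compute $o(\Pi)$ with a small generic perturbation of $g\circ\varphi$. By \eqref{eq:local}, only pairs $t,t'$ whose images under $\varphi$ are disjoint contribute. If one of these images has dimension less than $m$, the intersection number is $0$. Otherwise it is $g\varphi(t)\cdot g\varphi(t')$. Therefore
\[
o(\Pi)=\sum_{\{\sigma,\tau\}}(g\sigma\cdot g\tau)\,\varphi^*\sigma^*\otimes\varphi^*\tau^*=2\Theta(o(\Gamma))=\Theta(2o(\Gamma))=0 .
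\]

\smallskip
\emph{Step 3: collapsing the fibers.}
By (C) and (B), $\Pi$ is a subcomplex of a triangulation $X$ of $S^{2m}$. As in \cite{AP}, stellarly subdivide all faces outside $\Pi$ in order of decreasing dimension. This makes $\Pi$ an induced subcomplex. Do this a second time, and call the result $X$ again. A nonempty face $\eta$ disjoint from $\Pi$ corresponds to a chain $\eta_1\subset\dots\subset\eta_r$ of faces of the previous triangulation. The faces of $\Pi$ that can be joined to $\eta$ are the subsets of the single, possibly empty, face $\eta_1\cap\Pi$.

Extend $\varphi$ by the identity on the vertices outside $\Pi$, and let $\Phi\colon X\to\Delta$ be the resulting simplicial map onto its image. Then $\Gamma\subset\Delta$. Over points of $\Gamma$, the fibers of $\Phi$ are those of $\varphi$, since $\Pi$ is induced. If $y\notin\Gamma$, let $\eta$ be the set of vertices outside $\Gamma$ in the support of $y$. The fiber over $y$ lies in the simplex $\eta\cup(\eta_1\cap\Pi)$, on which $\Phi$ is linear, so this fiber is convex. Thus all fibers of $\Phi$ are acyclic.

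We conclude as in Wilder's monotone mapping theorem \cite{Wil}. The Vietoris--Begle theorem and Alexander duality give $H_*(\Delta;L)\cong H_*(S^{2m};L)$ and, for every point $y$ of $\Delta$,
\[
H_i(\Delta,\Delta\sm y;L)\cong H_i(X,X\sm\Phi^{-1}(y);L)\cong H^{2m-i}(\Phi^{-1}(y);L).
\]
The last group is $L$ for $i=2m$ and is zero otherwise. So $\Delta$ is a $2m$-dimensional homology sphere over $L$.
\end{proof}

\section{Proofs of theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Char k\ne2$ and $q\ge2$, the property fails by Proposition~\ref{prop:examples}. If $q=0$, it holds by Proposition~\ref{prop:q0}.

Suppose that $\Char k=2$. The Hodge--Riemann form is anisotropic by Proposition~\ref{prop:char2}, so it has an orthogonal basis $\ell^q,u_1,\dots,u_s$. Thus
\[
D_q=\deg(\ell^d)\prod_{i=1}^s\deg(\ell^{d-2q}u_i^2).
\]
By Proposition~\ref{prop:even}, the factors indexed by $i$ have even order along every bracket. Proposition~\ref{prop:q0} now gives the result.

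It remains to treat $q=1$ over an arbitrary field. If $d=2$, then $\Delta$ is a polygon and \cite[Proposition 5.1]{PP23} applies. Let $d\ge3$. We deduce the result from Proposition~\ref{prop:one} by the specialization and subdivision argument of \cite[Section 7]{LNS}. For a facet $G$, put
\[
M_G=\big(\deg(\ell^{d-2}x_ix_j)\big)_{i,j\notin G}.
\]
If $\det M_G\ne0$, then $\Hb^1(\Delta)=H^1(\Delta)$ and $\det M_G$ represents $D_1$.

Let $F$ be a non-face of size $d$. By Propositions~\ref{prop:formula} and~\ref{prop:one}, $\det M_G\in R$ and $\ev_F(\det M_G)\ne0$. Since $\ev_F([F])=0$, it follows that $\det M_G$ is nonzero and has order $0$ along $[F]$.

Now let $F$ be a facet, and let $\Delta'$ be the stellar subdivision of $F$ with new vertex $v$. As $F$ is a non-face of $\Delta'$, the form on $H^1(\Delta')$ is nondegenerate and its determinant has even order along $[F]$. Use the basis consisting of the $x_j$ with $j\in V\sm F$, together with $x_v$. By \eqref{eq:formula}, the Gram matrix is block diagonal, with blocks $M_F$ and $\deg_{\partial(F\cup v)}(\ell^{d-2}x_v^2)$. By \eqref{eq:simplex}, the second block has order $1$ along $[F]$. Hence $\det M_F$ is nonzero and has odd order along $[F]$.
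\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:middle}]
The form is defined over $\F_2(a_{i,j})$, so we may take $k=\F_2$. By Theorem~\ref{thm:main}, it suffices to show that $\ord_P(D_{d/2})$ is even for each irreducible polynomial $P$ that is not the bracket of a facet.

Let $\OO$ be the valuation ring of $P$. Choose a basis $y_1,\dots,y_s$ of the $\OO$-lattice in $\Hb^{d/2}(\Delta)$ spanned by the monomials. Since $R\subset\OO$, its Gram matrix $M$ has entries in $\OO$. Each vector $y_i^*$ of the dual basis pairs with every monomial to give an element of $\OO$. The identity \eqref{eq:parseval} holds for every nonzero $u$, so $(M^{-1})_{ii}=\deg((y_i^*)^2)\in\OO$.

As $P$ is not a square, some partial derivative $\partial$ has $\partial P\ne0$, and then $P\nmid\partial P$. Because $M$ is symmetric and the characteristic is $2$,
\[
\frac{\partial\det M}{\det M}=\sum_{i,j}(M^{-1})_{ij}\,\partial M_{ij}=\sum_i(M^{-1})_{ii}\,\partial M_{ii}\in\OO .
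\]
The left side is congruent to $\ord_P(\det M)\,\partial P/P$ modulo $\OO$. So $\ord_P(\det M)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oddp}]
Put $m=\lfloor d/2\rfloor$, so that $m+1=d-q$ and $q\le m$. Let $Z$ be $S^{m-1}$ with an $m$-cell attached by a map of degree $p$. The two-dimensional complex of this kind has a PL embedding in $\R^4$, and $Z$ is an iterated suspension of it. So $Z$ has a PL embedding in $\R^{m+2}\subset S^d$.

Let $N$ be a triangulation of the boundary of a regular neighborhood of $Z$ in $S^d$. The Mayer--Vietoris sequence and Alexander duality give
\[
\widetilde H_i(N)\cong\widetilde H_i(Z)\oplus\widetilde H^{d-1-i}(Z)\qquad(i<d-1)
\]
over any field. Thus $N$ is a homology sphere over $\F_2$, and its $h$-vector is symmetric. Its reduced Betti numbers over $L$ satisfy $\beta_i=0$ for $i<m-1$ and $\beta_{m-1}\ge1$. By Proposition~\ref{prop:skeleton}, the $m$-skeleton $\Gamma$ of $N$ is a subcomplex of a triangulation $\Delta$ of $S^{d-1}$.

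Schenzel's formula \cite{Sch} states that, for a linear system of parameters $\mu=(\mu_1,\dots,\mu_d)$ of $L[N]$,
\[
\dim\,(L[N]/(\mu))_j=h_j(N)+\binom dj\sum_{i=0}^{j-2}(-1)^{j-i}\beta_i .
\]
This equals $h_q(N)$ for $j=q$, and it equals $h_q(N)+\binom dq\beta_{m-1}$ for $j=d-q$. So for every linear form $y$,
\begin{equation}\label{eq:cokernel}
\dim\,\big(L[N]/(\mu_1,\dots,\mu_d,y^{d-2q})\big)_{d-q}\ge\binom dq .
\end{equation}
After extending $L$, this applies to generic linear forms. By semicontinuity, \eqref{eq:cokernel} holds for arbitrary linear forms $\mu_1,\dots,\mu_d,y$.

The rings $L[N]$ and $L[\Gamma]$ agree in degrees at most $m+1=d-q$, and $L[\Gamma]$ is a quotient of $L[\Delta]$. Hence, for every artinian reduction $A$ of $L[\Delta]$ and every $y\in A^1$, the cokernel of $y^{d-2q}\colon A^q\to A^{d-q}$ has dimension at least $\binom dq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
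Let $\Gamma$ be the $m$-skeleton of the simplex with $2m+3$ vertices, and let $\Delta\supset\Gamma$ be given by Proposition~\ref{prop:universal}. Let $A$ be an artinian reduction of $L[\Delta]$, and let $y\in A^1$. Then $A/(y)$ surjects onto a quotient of $L[\Gamma]$ by $2m+2$ linear forms. In degrees at most $m+1$, the ring $L[\Gamma]$ agrees with a polynomial ring in $2m+3$ variables. So this quotient is nonzero in degree $m+1$, and $y\colon A^m\to A^{m+1}$ is not surjective. As $A$ is Gorenstein with socle in degree $2m+1$, these two spaces have the same dimension. So the map is not injective either.
\end{proof}

\section{Further discussion}\label{sec:further}

Theorem~\ref{thm:main} leaves no case open for pseudomanifolds. For spheres our results are less complete. By Theorem~\ref{thm:main}, the generic artinian reduction of a homology sphere has the strong Lefschetz property in degrees $0$ and $1$ over every field, and hence in all degrees when $d\le4$. We do not know whether it can fail in degree $2$. The first open case is that of $4$-spheres, where (A) and (C) are not available. Our constructions also leave out $d=6$ and $d=8$ in odd characteristic, and all even $d\ge6$ in characteristic $0$.

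Theorem~\ref{thm:zero} does not decide whether the $g$-vector of every rational homology sphere satisfies McMullen's conditions. It shows that these conditions cannot always be obtained from a Lefschetz element in an artinian reduction of the Stanley--Reisner ring in characteristic $0$.

\end{document}
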